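\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\newcommand{\dOrb}{\partial\!\Orb}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcC}{\mathcal{C}}
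\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbE}{\mathbb{E}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbL}{\mathbb{L}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbV}{\mathbb{V}}
\newcommand{\mbX}{\mathbb{X}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bpi}{\boldsymbol{\pi}}

\begin{document}

\title{An Arithmetic Fundamental Lemma for Ramified Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

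The Arithmetic Fundamental Lemma (AFL) of W.~Zhang \cite{Z12} computes intersection numbers on unitary Rapoport--Zink spaces as derivatives of the orbital integrals of one explicit function. It concerns unramified quadratic extensions, and for these it is now a theorem \cite{Z21,MZ,ZZ}. Much less is known at ramified primes. Mihatsch \cite{Mih} proved in rank $2$ that a suitable test function exists, and noted the lack of a natural candidate. Rapoport, Smithling and Zhang conjectured the existence of such a function in every rank for their exotic smooth moduli spaces, and verified this in ranks $2$ and $3$, see \cite{RSZ1,RSZ2}. Their conjectures leave the function unspecified, so they predict no formula for the intersection numbers.

In this paper we write down a function with values in $\{0,\pm1\}$ and prove, in every even rank, that it satisfies an AFL without any correction term. We begin with the definitions needed to state this.

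Let $p$ be odd and let $E/F$ be a ramified quadratic extension of $p$-adic fields, with conjugation $a\mapsto\bar a$ and quadratic character $\eta$. Choose a uniformizer $\pi$ of $E$ with $\bar\pi=-\pi$ and put $\varpi=\pi^2$. We write $\mcO=\mcO_F$ and $\mbF_q=\mcO/\varpi$. Let $n=2m\geq 2$. Hermitian forms $(\ ,\ )$ are linear in the first variable. The dual of a lattice $\Lambda$ is taken with respect to the trace form, that is,
$$\Lambda^\vee=\{y\mid (y,\Lambda)\subset\pi^{-1}\mcO_E\}.$$
Up to scaling the form, the self-dual lattices are the $\pi$-modular lattices of \cite{RSZ1}. A hermitian space of dimension $n$ contains one if and only if it is split.

Let $S(F)=\{\gamma\in GL_n(E)\mid\gamma\bar\gamma=1\}$. For $\gamma\in S(F)$, the matrices
$$Y=\gamma+\gamma^{-1},\qquad A=\pi(\gamma-\gamma^{-1})$$
have entries in $F$. If both are integral and $\mcO^n$ has a basis of the form $x_1,Ax_1,\dots,x_m,Ax_m$, we set
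\begin{equation}\label{testfunction}
f(\gamma):=\eta\big(\det(x_1,Ax_1,\dots,x_m,Ax_m)\big).
\end{equation}
Otherwise we set $f(\gamma):=0$. The sign does not depend on the basis, and $f\in C_c^\infty(S(F))$.

Consider triples $(\gamma,u,v)$ with $\gamma\in S(F)$, $u\in F^n$ a column and $v\in F^n$ a row. Such a triple is regular semi-simple if $\det(v\gamma^{i+j}u)_{0\leq i,j<n}\neq0$. In this case we define, with $\Vol(GL_n(\mcO))=1$,
$$\Orb(\gamma,u,v;s):=\int_{GL_n(F)}f(h^{-1}\gamma h)\,1_{\mcO^n}(h^{-1}u)\,1_{\mcO^n}(vh)\,\eta(\det h)|\det h|^s\,dh.$$
Its value and derivative at $s=0$ are denoted by $\Orb(\gamma,u,v)$ and $\dOrb(\gamma,u,v)$. The transfer factor is
$$\omega(\gamma,u):=\eta\big(\det(u,Au,Yu,AYu,\dots,Y^{m-1}u,AY^{m-1}u)\big).$$
If this determinant is zero, the orbital integral vanishes identically and we put $\omega=1$.

Let $V$ be a hermitian space of dimension $n$. A pair $(g,x)\in U(V)\times V$ is regular semi-simple if $x$ is a cyclic vector for $g$. It matches $(\gamma,u,v)$ if $g$ and $\gamma$ have the same characteristic polynomial and $(g^ix,x)=v\gamma^iu$ for all $i$.

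\begin{thm}\label{thmFL}
If $(\gamma,u,v)$ matches a regular semi-simple pair $(g,x)\in U(V)\times V$, then
$$\omega(\gamma,u)\Orb(\gamma,u,v)=\#\{\Lambda\subset V\mid\Lambda=\Lambda^\vee,\ g\Lambda=\Lambda,\ x\in\Lambda\}.$$
In particular, the left hand side is zero if $V$ is non-split.
\end{thm}

For the geometric side let $F=\mbQ_p$, and let $\breve E$ be the completed maximal unramified extension of $E$. Let $\mbE/\overline{\mbF}_p$ be the principally polarized formal group of height $2$ and dimension $1$ with an action of $\mcO_E$. Let $\mcE/\mcO_{\breve E}$ be its canonical lift.

The exotic smooth Rapoport--Zink space $\mcN=\mcN_n$ over $\Spf\mcO_{\breve E}$ classifies $p$-divisible groups $X$ of height $2n$ with an $\mcO_E$-action $\iota$, a compatible polarization $\lambda$ with kernel $X[\pi]$, and a quasi-isogeny modulo $\pi$ to a fixed supersingular object $\mbX$ which respects $\iota$ and $\lambda$. One requires that
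$$\mcL:=(\iota(\pi)-\pi)\Lie X$$
is locally a direct summand of rank one. This is a restatement of the Kottwitz, wedge and spin conditions.

We give $\mbV=\Hom^0_{\mcO_E}(\mbE,\mbX)$ the form $(x,y)=p^{-1}\lambda_{\mbE}^{-1}y^\vee\lambda_{\mbX}x$. It is the non-split space of dimension $n$, and $U(\mbV)$ acts on $\mcN$. For $x\neq0$, let $\mcZ(x)\subset\mcN$ be the locus where $x$ deforms to a homomorphism $\mcE\to X$. For regular semi-simple $(g,x)$, we intersect the graph $\Gamma_g$ with the diagonally embedded $\mcZ(x)$:
$$\Int(g,x):=\chi\big(\mcN\times\mcN,\ \mcO_{\Gamma_g}\otimes^{\mbL}\mcO_{\Delta(\mcZ(x))}\big).$$
The following theorem is our main result.

\begin{thm}[Ramified AFL]\label{thmAFL}
Let $F=\mbQ_p$. If $(\gamma,u,v)$ matches a regular semi-simple pair $(g,x)\in U(\mbV)\times\mbV$, then
$$2\,\omega(\gamma,u)\,\dOrb(\gamma,u,v)=-\Int(g,x)\cdot\log p.$$
\end{thm}

No relation between $p$ and $n$ is assumed, and the length of $x$ is arbitrary. For $n=2$, the divisor $\mcZ(x)$ is a sum of quasi-canonical divisors whose levels grow with the valuation of $(x,x)$. Corollary \ref{closed} turns the theorem into a finite formula for $\Int(g,x)$.

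Vectors of unit length give the version for $U(n-1)\subset U(n)$. Fix vectors $x_0$ and $x_1$ of the same length $b\in\mcO^\times$ in the split and in the non-split space, and a self-dual lattice $\Lambda_0\ni x_0$. Take $u=e_n$ and $v=b\cdot{}^te_n$, and write $\omega(\gamma)=\omega(\gamma,u)$. A lattice which contains $u$ and on which $v$ is integral splits off $\mcO u$. So the integral above becomes the usual orbital integral $\Orb_\gamma(f,s)$ over $GL_{n-1}(F)$. Likewise $U(x_0^\perp)$ permutes the self-dual lattices containing $x_0$ transitively. We give volume one to $U(x_0^\perp)\cap\Stab(\Lambda_0)$.

\begin{cor}\label{corgroup}
The function $f$ is a transfer of $(1_{\Stab(\Lambda_0)},0)$. If $F=\mbQ_p$ and a regular semi-simple $\gamma$ matches $g\in U(\mbV)$, then $2\,\omega(\gamma)\,\dOrb_\gamma(f)=-\Int(g,x_1)\cdot\log p$.
\end{cor}

By a theorem of Yao \cite{Yao}, $\mcZ(x_1)$ consists of two copies of the exotic smooth space of rank $n-1$. So Corollary \ref{corgroup} is an identity of the type conjectured in \cite{RSZ2}, with the factor $2$ predicted there.

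Explicit test functions for maximal parahoric level were found by Z.~Zhang \cite{ZZ} when $E/F$ is unramified. For ramified $E/F$, further transfer conjectures are stated in \cite{LRZ}, and Li and Liu \cite{LL} proved the Kudla--Rapoport formula on $\mcN$. We do not treat $p=2$ or test functions of odd rank here.

The proof has three ingredients. The first is that both sides are unchanged under a few elementary operations on $(g,x)$, one of which lowers the rank by two. The second is invariance under $SL_2(\mcO)$ in a Weil representation. This idea is due to Zhang \cite{Z21} and Beuzart-Plessis \cite{BP}. For intersection numbers we establish it globally, using Zhang's derived CM cycles, cycles of degree zero as in \cite{MZ}, and the method of \cite{BKY} for CM values of Borcherds products.

In the unramified case these two ingredients suffice. In the ramified case they fail when all eigenvalues of $g$ are close to $\pm1$. The third ingredient is a vanishing criterion, Theorem \ref{vanishing}, which settles this case by blowing up the two singular points of the surface $A^2=\varpi(Y^2-4)$.

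The paper is organized as follows. Section 2 contains the local geometry. In Section 3 we study the orbital integrals, and prove the vanishing criterion and Theorem \ref{thmFL}. Theorem \ref{thmAFL} is proved in Section 4.

\section{Deformation loci and their intersections}

Let $\mcA=\mcO_E[T,T^{-1}]$, with the involution that extends $a\mapsto\bar a$ by $\bar T=T^{-1}$. For a regular semi-simple pair $(g,x)$, we let $T$ act as $g$ and put $R=\mcA x$. The pair is called \emph{integral} if $R$ is a lattice, $R\subset R^\vee$ and $\det g\equiv1\bmod\pi$.

If $\Lambda$ is self-dual, then $\pi(\ ,\ )$ induces a symplectic form on $\Lambda/\pi\Lambda$. So the set counted in Theorem \ref{thmFL} is empty unless $(g,x)$ is integral. Except in Lemma \ref{flat}, we assume in this section that $F=\mbQ_p$.

\subsection{Special divisors}\label{divisors}
We use the following facts from \cite[\S3]{RSZ1} and \cite[\S2]{LL}. The space $\mcN$ is formally smooth of relative dimension $n-1$, and the irreducible components of $\mcN_{\rm red}$ are projective. The condition on $\mcL$ defines the flat local model. Each $\mcZ(x)$ is a Cartier divisor, and the intersection of the $\mcZ(x)$ over a basis of $\mbV$ is a proper scheme.

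The polarization is the composite of $\iota(\pi)$ and an isomorphism. Hence, if $x$ and $y$ are homomorphisms over a non-empty base, then $(x,y)\in\pi^{-1}\mcO_E$ and
\begin{equation}\label{endo}
\pi(\,\cdot\,,y)\,x\ \text{ is an endomorphism of }X.
\end{equation}
Let $\mcN^g$ be the fixed locus of $g$. Then $\mcZ(x)\cap\mcN^g$ lies in all $\mcZ(g^ix)$, so it is proper and $\Int(g,x)$ is defined. This intersection is empty unless $(g,x)$ is integral. For the condition on $\det g$, note that the Dieudonn\'e module of a fixed point is a self-dual hermitian lattice.

Let $H\subset\mbV$ be a self-dual lattice of rank $2$, and let $\mcZ(H)$ be the locus to which all of $H$ deforms. By \eqref{endo}, $H\otimes_{\mcO_E}\mcE$ is an orthogonal direct factor of $X$ over $\mcZ(H)$. Since $\iota(\pi)-\pi$ kills $\Lie\mcE$, passing to the complement gives
\begin{equation}\label{split}
\mcZ(H)\cong\mcN_{n-2}.
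\end{equation}
The stabilizer of $H$ acts through $U(H^\perp)$. For $y\in H$ and $0\neq y'\in H^\perp$, the divisor $\mcZ(y+y')$ restricts to $\mcZ(y')$.

Let $I$ be the ideal of $\mcZ(x)$. By Grothendieck--Messing theory, the obstruction to deforming $x$ modulo $I^2$ is a section of $I/I^2\otimes\mcL$. It generates this sheaf, because $x$ deforms no further than $\mcZ(x)$. So $I/I^2\cong\mcL^{-1}|_{\mcZ(x)}$. The next lemma is Howard's argument for linear invariance \cite{How}.

\begin{lem}\label{linear}
Let $\mcF$ be a coherent sheaf on a closed formal subscheme $\mathcal Y\subset\mcN$. If $Z=\mcZ(x)\cap\mathcal Y$ is a proper scheme, then $\chi(\mcF\otimes^{\mbL}\mcO_{\mcZ(x)})$ depends on $x$ only through $Z$.
\end{lem}
\begin{proof}
Let $\mcF'\subset\mcF$ be the largest subsheaf killed by a power of the ideal of $Z$. The quotient contributes $\chi(\mcF/\mcF'\otimes\mcO_Z)$. The sheaf $\mcF'$ is a successive extension of $\mcO_Z$-modules $\mathcal G$, each of which contributes $\chi(\mathcal G)-\chi(\mathcal G\otimes\mcL^{-1})$.
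\end{proof}

\subsection{Operations on pairs}
The following lemma holds for any $F$ and $V$. Its proof uses the classical rotation between two nearby projections \cite[I, \S4.6]{Kato}.

\begin{lem}\label{flat}
Let $n\geq4$, let $(g,x)$ be integral, and suppose that $H=\langle x,g^{-1}x\rangle$ is self-dual. Let $p_1,p_2$ be the orthogonal projections onto the spans of $H$ and $g^{-1}H$. There is a unitary $\rho$ with $g\rho H=H$ such that $\rho-1$ is a noncommutative polynomial over $\mcO$ in $p_1,p_2$ without constant term. The pair
$$g^\flat=g\rho|_{H^\perp},\qquad x^\flat=(1-p_1)g^{-2}x$$
is regular semi-simple and integral, and $R^{\flat\vee}/R^\flat\cong R^\vee/R$ as $\mcA$-modules.
\end{lem}
\begin{proof}
Put $M=H+g^{-1}H$. The alternating form on the three-dimensional space $M/\pi M$ has a one-dimensional radical, and both $1-p_i$ project onto it. So $d=(p_1-p_2)^2$ is zero on $M/\pi M$. It maps $V$ into the span of $M$ and is therefore topologically nilpotent.

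The self-adjoint operator $s=1-p_1-p_2$ satisfies $s^2=1-d$, $sp_1=p_2s$ and $sp_2=p_1s$. Hence $\rho=s(1-d)^{-1/2}$ is a unitary involution which exchanges $p_1$ and $p_2$. The $p_i$ preserve $R$, so they generate a finite $\mcO$-algebra, and $\rho$ has the stated form. In particular $\rho R=R$ and $\rho H=p_2R=g^{-1}H$. Since $p_iR^\vee\subset M$, we also have
\begin{equation}\label{rho}
(\rho-1)R^\vee\subset M\subset R.
\end{equation}

Let $R^\flat$ be generated by $x^\flat$ under $g^\flat$ and its inverse. Then $M\subset H\oplus R^\flat\subset R$. The middle module is stable under $g\rho$, and under $\rho$ by \eqref{rho}. So it equals $R$. Again by \eqref{rho}, $g$ and $g\rho$ act in the same way on $R^\vee/R$.

Finally, $\rho$ is trivial on $M^\perp$ and on the quotient of $V$ by the span of $M$, and has eigenvalues $1,-1,-1$ on $M/\pi M$. So $\det\rho=1$. As $g\rho$ preserves the self-dual lattice $H$, we get $\det g^\flat\equiv1\bmod\pi$.
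\end{proof}

\begin{prop}\label{moves}
Let $(g,x)\in U(\mbV)\times\mbV$ be integral.\smallskip\\
\emph{a)} If $d\in\mcA$ acts invertibly on $R$, then $\Int(g,dx)=\Int(g,x)$.\smallskip\\
\emph{b)} Let $r=1+\kappa(\,\cdot\,,x)x$ be unitary, with $\kappa\in\pi\mcO_E$. Then $\Int(gr,x)=\Int(g,x)$.\smallskip\\
\emph{c)} In the situation of Lemma \ref{flat}, $\Int(g,x)=\Int(g^\flat,x^\flat)$.
\end{prop}
\begin{proof}
For a), apply Lemma \ref{linear} to the sheaves $\mathrm{Tor}_i(\mcO_{\Gamma_g},\mcO_\Delta)$ on $\mcN^g$.

For a closed immersion $j:\mathcal Y\to\mathcal W$ into a formally smooth space and a morphism $a:\mathcal Y\to\mathcal W$, write $\langle\mathcal Y,a\rangle_{\mathcal W}=\chi(\mathcal Y,\mbL(j,a)^*\mcO_\Delta)$. Then $\Int(g,x)=\langle\mcZ(x),g\rangle_{\mcN}$. By \eqref{endo}, $r$ is an automorphism of $X$ over $\mcZ(x)$, so it acts trivially on $\mcZ(x)$. This proves b).

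Suppose that $\mathcal W'\subset\mathcal W$ is a formally smooth divisor containing $\mathcal Y$, and that $\mathcal Y'=a^{-1}(\mathcal W')$ is a Cartier divisor in $\mathcal Y$. The diagonal meets $\mathcal W'\times\mathcal W$ transversally in the diagonal of $\mathcal W'$. Base change along the divisor $\mathcal W'\times\mathcal W'\subset\mathcal W'\times\mathcal W$ then gives $\langle\mathcal Y,a\rangle_{\mathcal W}=\langle\mathcal Y',a\rangle_{\mathcal W'}$.

By \eqref{split}, $\mcZ(x)$ is formally smooth along $\mcZ(H)$. So after completing along $\mcZ(x)\cap\mcN^g$, we can apply this rule twice:
$$\langle\mcZ(x),g\rangle_{\mcN}=\langle\mcZ(H),g\rangle_{\mcZ(x)}=\langle\mcZ(H)\cap\mcZ(g^{-1}H),g\rangle_{\mcZ(H)}.$$
The last intersection is $\mcZ(x^\flat)\subset\mcN_{n-2}$. Over it $p_1$ and $p_2$ are endomorphisms, so $\rho$ acts trivially there. We may therefore replace $g$ by $g\rho$, which acts on $\mcZ(H)$ as $g^\flat$.
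\end{proof}

\subsection{Deformation lengths at fixed points}\label{fixed}
Let $C\subset\mcN_{\rm red}$ be a projective curve and put $G_C(x)=\chi(\mcO_C\otimes^{\mbL}\mcO_{\mcZ(x)})$. This function has bounded support since $C$ is quasi-compact. By Lemma \ref{linear} it is invariant under the lattice of homomorphisms defined over $C$. So it extends to an element of $C_c^\infty(\mbV)$.

We need the analogue for horizontal curves. Normalize the valuation of an algebraic closure $\Omega$ of $\breve E$ by $\val(\pi)=1$. For an $\Omega$-point $z$ of the generic fiber, let $G_z(x)$ be the valuation at $z$ of a local equation of $\mcZ(x)$.

Let $g\in U(\mbV)$ have separable characteristic polynomial. Write $E[g]=\prod K_i$ with $K_i=E\otimes_FF_i$, where the $F_i$ are the field factors of the subalgebra fixed by the involution. Then $\mbV=\bigoplus\mbV_i$ with $\mbV_i$ a hermitian line over $K_i$, and we fix isomorphisms $\mbV_i\cong K_i$. We write $x=x_i+x^i$ with $x_i\in\mbV_i$ and $x^i\perp\mbV_i$. The index $i$ is called non-split if $K_i$ is a field. In this case, let $\mbV^{(i)}$ be the space obtained by replacing $\mbV_i$ with the other hermitian line over $K_i$. It is a split space.

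\begin{prop}\label{horizontal}
The generic fiber of $\mcN^g$ is reduced of dimension zero. Its $\Omega$-points $z$ correspond to the triples $(i,\sigma,\Lambda)$, where $i$ is non-split, $\sigma:K_i\to\Omega$ is an embedding with $\sigma(\pi)=-\pi$, and $\Lambda\subset\mbV^{(i)}$ is a self-dual $g$-stable lattice. The function
$$x\longmapsto G_z(x)-1_\Lambda(x^i)\max\{\val\sigma(x_i),0\}$$
extends to an element of $C_c^\infty(\mbV)$.
\end{prop}
\begin{proof}
A quasi-homomorphism $x$ induces a map from the Hodge filtration of $\mcE$ to $\mcL_z\otimes\mbQ$, which we denote by $s_z(x)$. The period morphism sends $z$ to the class of $s_z$ in a projective space. It is \'etale and equivariant \cite[Proposition 5.17]{RZ}. The fixed points of $g$ on the target are reduced. They correspond to the homomorphisms $\sigma:E[g]\to\Omega$ with $\sigma(\pi)=-\pi$.

At such a point, the filtered isocrystal is a direct sum over the field factors of $E[g]$. Each summand has rank one over its field, so it is weakly admissible if and only if its Newton and Hodge numbers agree. Compared with a power of $\mcE$, the dimension of the Lie algebra is raised by one for the factor of $\sigma$, and lowered by one for the conjugate factor. So the point is weakly admissible exactly if $\sigma$ factors through a non-split $K_i$. It then comes from a $p$-divisible group, by \cite{CF} and \cite[Corollary 2.2.6]{Kis}.

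The fiber of the period morphism is the set of self-dual lattices in the hermitian space $W_z=\Hom_E(V_p\mcE,V_pX)$, see \cite[Proposition 5.37]{RZ}. This space has an action of $E[g]$ and contains the $\mbV_j$ with $j\neq i$. By \cite[Proposition 1.20]{RZ}, its class differs from that of $\mbV$ by the image of the Hodge cocharacter in $H^1(F,U(\mbV))=\mbZ/2$, which is non-trivial. So $W_z\cong\mbV^{(i)}$, and the description of the fixed points follows.

By Tate's theorem, $\Hom_{\mcO_E}(\mcE,X_z)=\Lambda\cap\mbV_i^\perp$. The function $G_z$ has bounded support, is invariant under this group, and is finite and locally constant outside it. For small $x$, Grothendieck--Messing theory for the ideal $(p)$ gives
$$G_z(x)=\val s_z(x)=\val\sigma(x_i)+\mathrm{const}.$$
This proves the last claim.
\end{proof}

\section{Analytic theory}

In this section $F$ is any $p$-adic field.

\subsection{Orbital integrals as sums over lattices}
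The fixed ring of the involution on $\mcA$ is
$$\mcA_0=\mcO[Y,A]/(A^2-\varpi(Y^2-4)),\qquad Y=T+T^{-1},\quad A=\pi(T-T^{-1}).$$
Let $L$ be an $\mcA_0$-module which is finite free over $\mcO$. We call $L$ \emph{good} if $L/\varpi L$ is free over $\mbF_q[A]/A^2$. Equivalently, $L$ has a basis $x_1,Ax_1,\dots,x_r,Ax_r$. Given a volume form on $L\otimes F$, let $\theta(L)$ be $\eta$ of the determinant of such a basis. This is well defined, since an element of $GL_r(\mbF_q[A]/A^2)$ has square determinant over $\mbF_q$. If $L$ is not good, put $\theta(L)=0$.

\begin{lem}\label{sign}
Let $L'\subset L$ have finite index, with $L'$ good. Then $\epsilon(L/L'):=\theta(L)\theta(L')$ depends only on the $\mcA_0$-module $L/L'$.
\end{lem}
\begin{proof}
Let $M'\subset M$ be a second such pair with the same quotient $N$, and put $C=L\times_NM$. There is an exact sequence $0\to M'\to C\to L\to0$. Free modules over $\mbF_q[A]/A^2$ are injective, so $C$ is good if and only if $L$ is good. In that case, a basis of $M'$ as above and lifts of the $x_i$ for $L$ give such a basis of $C$. Hence $\theta(C)\theta(L'\oplus M')=\theta(L)\theta(L')$. The left hand side is symmetric in the two pairs.
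\end{proof}

Suppose that $\gamma\in S(F)$ admits a good lattice in $F^n$. Then the vectors $x_i$ and $\pi^{-1}Ax_i$ span a $\gamma$-stable $\mcO_E$-lattice. Modulo $\pi$, the matrix of $2\gamma=Y+\pi^{-1}A$ in this basis has the form $\left(\begin{smallmatrix}B&B^2-4\\1&B\end{smallmatrix}\right)$, so $\det\gamma\equiv1$. In proving our theorems we may therefore assume that the characteristic polynomial $\chi$ of $\gamma$ and $g$ is integral, with $\chi(0)\equiv1\bmod\pi$. Otherwise all terms are zero.

Put
$$\mcQ=\bigoplus_{0\leq i<m}(\mcO\,Y^i\oplus\mcO\,AY^i),\qquad\mcP=Y^m+\mcQ.$$
The polynomials $\chi$ as above correspond to the elements of $\mcP$ by $P=\alpha T^{-m}\chi(T)$, where $\alpha=2/(1+\chi(0))$. Fix $P\in\mcP$. Put $R_0=\mcA_0/P$, $K_0=R_0\otimes F$ and $K=K_0\otimes E$. The ring $R_0$ is free of rank $n$ over $\mcO$, and $A$ is nilpotent in $R_0/\varpi$. By Nakayama's lemma, $\mcQ\to R_0$ is bijective. In particular $R_0$ is good. We identify $\mcQ$ with $R_0$.

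For $Q\in K_0^\times$ and $y\in K$, put
$$\mu_Q(y)=\frac1\pi\sum_{P(\lambda)=0}\Res_{T=\lambda}\frac{yQ}{P}\,\frac{dT}{T}.$$
The residue pairing on $\mcA/P$ is perfect, and the involution changes the signs of $\pi$ and $dT/T$. So a regular semi-simple pair $(g,x)$ with polynomial $P$ determines a unique $Q\in K_0^\times$ with $(yx,x)=\mu_Q(y)$, and every $Q$ occurs. Moreover $R^\vee=Q^{-1}R$. Taking invariants, we see that the dual of $R_0$ with respect to $\mu_Q$ is $Q^{-1}R_0$. The integral pairs are classified by
$$X_m=\{(P,Q)\in\mcP\times\mcQ\mid P,Q\text{ coprime in }E[T,T^{-1}]\}.$$
We call $(P,Q)$ split or non-split according to its hermitian space.

Let $(\gamma,u,v)$ match $(g,x)$. The map $y\mapsto yu$ identifies $K_0$ with $F^n$ and $\mu_Q$ with $v$. For $L=h\mcO^n$ stable under $\mcA_0$, we have $f(h^{-1}\gamma h)\eta(\det h)=\theta(L)$. Also $\omega(\gamma,u)=\theta(R_0u)$. Therefore
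\begin{equation}\label{zeta}
\begin{gathered}
\omega(\gamma,u)\Orb(\gamma,u,v;s)=\Vol(R_0u)^s\,\zeta(P,Q;s),\\
\zeta(P,Q;s):=\sum_{R_0\subset L\subset Q^{-1}R_0}\epsilon(L/R_0)\,q^{s\len(L/R_0)}.
\end{gathered}
\end{equation}
The sum runs over $R_0$-modules and is empty unless $Q\in R_0$. We write $\Lat(P,Q)$ for the number of lattices in Theorem \ref{thmFL}. If $F=\mbQ_p$ and $(P,Q)$ is non-split, we write $\Int(P,Q)$ for $\Int(g,x)$.

\begin{lem}\label{formal}
Let $\delta$ be one of the functions $\zeta(\,\cdot\,;s)$, $\Lat$ and $\Int$, and let $(P,Q)\in X_m$. Then\smallskip\\
\emph{(A)} $\delta(P,d^2Q)=\delta(P,Q)$ for $d\in R_0^\times$,\smallskip\\
\emph{(B)} $\delta(P+cQ,Q)=\delta(P,Q)$ for $c\in\mcO$.\smallskip\\
If $\mu_Q(A)$ is a unit and $m\geq2$, there is a pair $(P^\flat,Q^\flat)\in X_{m-1}$ at which all three functions have the same values as at $(P,Q)$. These three operations preserve splitness. If $\mu_Q(A)$ is a unit and $m=1$, then $(P,Q)$ is split and $\zeta=\Lat=1$.
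\end{lem}
\begin{proof}
By Lemma \ref{sign}, $\zeta$ depends only on the ideal generated by $P$ and $Q$. The same holds for $\Lat$, which counts the ideals $J\subset\mcA/(P,Q)$ whose annihilator is $\bar J$. This gives (A) and (B) for these two functions. Property (A) for $\Int$ is Proposition \ref{moves} a).

The element $\mu_Q(A)=\pi\big((gx,x)-(x,gx)\big)$ is a unit exactly if $\langle x,g^{-1}x\rangle$ is self-dual. For $m=1$ this means $R=R^\vee$. For $m\geq2$ we apply Lemma \ref{flat} and Proposition \ref{moves} c), noting that $R^\vee/R\cong\mcA/(P,Q)$.

It remains to realize (B) on a fixed hermitian space. Let $\nu\in\pi\mcO_E$ be the value of $Q/P$ at $T=\infty$. By partial fractions,
$$G(T):=\big(g(T-g)^{-1}x,x\big)=\pi^{-1}(Q/P-\nu).$$
Setting $T=0$ gives $\pi(x,x)=\nu-\bar\nu$. It follows that $r=1+\kappa(\,\cdot\,,x)x$ is unitary for $\kappa=\pi c/(1-c\nu)$. The characteristic polynomial of $gr$ is
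$$\chi\cdot(1-\kappa G)=\chi\cdot(1-cQ/P)/(1-c\nu).$$
The function $G$ attached to $(gr,x)$ is
$$\frac{(1+\kappa(x,x))\,G}{1-\kappa G}=\frac{\Nm(1-c\nu)}{\pi}\cdot\frac{Q}{P-cQ}+\mathrm{const}.$$
So $(gr,(1-c\nu)^{-1}x)$ has invariants $(P-cQ,Q)$. Now use Proposition \ref{moves} b).
\end{proof}

\subsection{Germ expansions and the Weil representation}\label{weil}
Let $P$ be separable. Write $K_0=\prod F_i$, $\eta_i=\eta\circ\Nm_{F_i/F}$ and $|\cdot|_i=|\Nm_{F_i/F}(\cdot)|$. We replace $Q$ by the variable $\xi\in K_0^\times$ for which $\mu_Q=\tr(\xi\,\cdot\,)$. A function $\delta$ on $X_m$ then defines a function $\delta_P$ of $\xi$, extended by zero to $K_0^\times$.

Let $\mcK_i$ be the space of locally constant functions on $F_i^\times$ with bounded support which near $0$ have the form $a+b\,\eta_i(\xi)$ if $\eta_i\neq1$, and $a+b\log|\xi|_i$ if $\eta_i=1$. Put $\mcK=\bigotimes\mcK_i$. For $\Phi\in C_c^\infty(K_0\times K_0)$, let
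$$O(\xi,\Phi,s)=\int_{K_0^\times}\Phi(t^{-1},t\xi)\,\eta(\Nm t)\,|\Nm t|^s\,d^\times t.$$
Let $K^1\subset K^\times$ be the group of elements of norm one over $K_0$. For a hermitian line $V$ over $K$ and $\phi\in C_c^\infty(V)$, let $O(\xi,\phi)=\int_{K^1}\phi(tx)\,dt$ if $x\in V$ has length $\xi$. Put $O(\xi,\phi)=0$ if there is no such $x$.

We recall the classical theory of these integrals \cite[\S\S1, 3, 4]{JL}. The map $\Phi\mapsto O(\cdot,\Phi,0)$ has image $\mcK$. The space $\mcK$ is the direct sum, over the hermitian lines $V$, of the images of $\phi\mapsto O(\cdot,\phi)$. Let $\psi$ be a character of $F$ of conductor $\mcO$. Then the Weil representations of $SL_2(K_0)$ for $\psi\circ\tr$ all induce the same action on $\mcK$. Up to the factor $|\xi|_i^{1/2}$, the space $\mcK_i$ is the Kirillov model of the principal series $1\boxplus\eta_i$ of $GL_2(F_i)$.

Write $n(b)$ and $n^-(b)$ for the upper and lower unipotent matrices. The element $n(b)$ multiplies by $\psi(\tr b\xi)$. For a unit $d$, the element $\mathrm{diag}(d,d^{-1})$ sends $\delta(\xi)$ to $\pm\delta(d^2\xi)$. We use two further properties of these representations.\smallskip\\
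(K1) A non-zero vector has bounded stabilizer, because matrix coefficients vanish at infinity.\smallskip\\
(K2) If $\eta_i$ is ramified, then no non-zero vector is fixed by $SL_2(\mcO_{F_i})$.

\begin{lem}\label{descent}
The function $\Lat_P$ lies in $\mcK$ and is fixed by $SL_2(\mcO)$. There is a family $\Phi_s$ of $SL_2(\mcO)$-invariant functions, polynomial in $q^{\pm s}$, with $\zeta_P(\xi;s)=O(\xi,\Phi_s,s)$.
\end{lem}
\begin{proof}
The characteristic function of a self-dual lattice in an even-dimensional quadratic space over $F$ is fixed by $SL_2(\mcO)$. In each $V$, the self-dual $\mcA$-stable lattices $\Lambda$ form finitely many $K^1$-orbits. So $\Lat_P$ is a finite linear combination of the $O(\cdot,1_\Lambda)$.

Likewise the $R_0$-lattices $L\subset K_0$ form finitely many $K_0^\times$-orbits, and $\theta(tL)=\eta(\Nm t)\theta(L)$. The condition in \eqref{zeta} says that $1\in L$ and that $\xi$ lies in the trace dual $L^*$. So we can take
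$$\Phi_s=\sum_{L\bmod K_0^\times}\frac{\theta(L)\theta(R_0)}{\Vol(\Stab L)}\Big(\frac{\Vol L}{\Vol R_0}\Big)^s\,1_{L\times L^*}.\qedhere$$
\end{proof}

For $\eta_i\neq1$, let $D_i$ be the operator which sends an element of $\mcK_i$ with germ $a+b\,\eta_i$ to
$$1_{\mcO_{F_i}}(\xi)\,\log|\xi|_i\,\big(a-b\,\eta_i(\xi)\big).$$
We apply it to the $i$-th factor of $\mcK$. The next lemma is the germ expansion of \cite[\S3.2]{Mih}, used one factor at a time.

\begin{lem}\label{germ}
Modulo $\mcK$, we have
$$2\,\frac{d}{ds}\Big|_{s=0}|\Nm\xi|^{s/2}\zeta_P(\xi;s)\equiv\sum_{\eta_i\neq1}D_i\,\zeta_P(\xi;0).$$
\end{lem}
\begin{proof}
By Lemma \ref{descent} and the Leibniz rule, it suffices to treat $O(\xi,\Phi,s)$ for one field $F_i$ and a fixed $\Phi$. For small $\xi$,
$$|\xi|_i^{s/2}O(\xi,\Phi,s)=a(s)|\xi|_i^{s/2}+b(s)\eta_i(\xi)|\xi|_i^{-s/2},$$
where $a(s)$ and $b(s)$ are the Tate integrals of $\Phi$ along the two axes. If $\eta_i\neq1$, they are regular at $s=0$ and the claim follows by differentiating. If $\eta_i=1$, they have at most simple poles, with opposite residues. The derivative is then affine in $\log|\xi|_i$ and lies in $\mcK_i$.
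\end{proof}

\subsection{A vanishing criterion}

\begin{thm}\label{vanishing}
Let $\delta:X_m\to\mbC$ satisfy \emph{(A)}, \emph{(B)} and the following two conditions.\smallskip\\
\emph{(C)} $\delta(P,Q)=0$ whenever $\mu_Q(A)$ is a unit.\smallskip\\
\emph{(D)} For a dense set of separable $P\in\mcP$, the function $\delta_P$ lies in $\mcK$ and is fixed by $SL_2(\mcO)$.\smallskip\\
Then $\delta=0$.
\end{thm}
\begin{proof}
\emph{Step 1: $\delta$ is locally constant.} Let $I\subset\mcA_0$ be the ideal generated by $P$ and $Q$. It contains a power of $\varpi$, so $\varpi I\cap\mcQ$ is open in $\mcQ$. For $y$ in this set, $Q+y$ lies in $(1+\varpi R_0)Q$. So by (A), adding $y$ to $Q$ changes neither $\delta$ nor $I$. Together with (B), the chain
$$(P,Q),\ (P,Q+y),\ (P+Q+y,Q+y),\ (P+Q+y,Q),\ (P+y,Q)$$
shows the same for $P$.

We call the polynomials in (D) generic. Let $P$ be generic and $b\in K_0$. From the formula for $n(b)$ and conjugation by the Weyl element, we get the implication
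\begin{equation}\label{star}
\mu_Q(b)\in\mcO\text{ whenever }\delta(P,Q)\neq0\quad\Longrightarrow\quad n(b)\text{ and }n^-(b)\text{ fix }\delta_P.
\end{equation}

\emph{Step 2: If $\delta(P,Q)\neq0$, then all roots $\lambda$ of $P$ satisfy $|\lambda-\lambda^{-1}|\leq|\pi|$.} This is a closed condition, so we may take $P$ generic. By (C), we can apply \eqref{star} to $b=A/\varpi$. The element $n(b)n^-(1)$ then fixes $\delta_P$ and has trace $2+b$. By (K1), $b$ is integral over $\mcO$. This is the claim.

Assume from now on that $\delta(P,Q)\neq0$ for some pair. By Step 2 there are $e\in\{\pm1\}$ and $a\geq1$ with
$$P\equiv(Y-2e)^a(Y+2e)^{m-a}\bmod\pi\mcA.$$
Fix $e$ and $a$. Let $\Sigma$ be the set of pairs in the support of $\delta$ which satisfy this congruence. The $m+1$ polynomials $(Y-2)^j(Y+2)^{m-j}$ are linearly independent over $\mbF_q$. By (B) and Step 2, the reductions of $P-Q$, $P$ and $P+Q$ are among them, so they coincide. Hence $\Sigma$ is stable under $(P,Q)\mapsto(P\pm Q,Q)$.

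\emph{Step 3: Blowing up.} Substitute $T=e(1+\pi t)/(1-\pi t)$. For $G\in\mcO Y^m+\mcQ$, put
$$G^\natural=\varpi^{-a}(1-\varpi t^2)^mG\in F[t].$$
Let $(P,Q)\in\Sigma$. Then
$$P^\natural=e^m\alpha\,\pi^{-2a}\prod_{P(\lambda)=0}\big((e-\lambda)+\pi t(e+\lambda)\big).$$
Exactly $2a$ roots satisfy $|\lambda-e|\leq|\pi|$, and the others satisfy $|\lambda+e|\leq|\pi|$. So $P^\natural\in\mcO[t]$, and its reduction $\tilde P\in\mbF_q[t]$ has degree $2a$ and leading coefficient $e^m2^n$. The same holds for $P+Q$. Hence $Q^\natural\in\mcO[t]$, and its reduction $\tilde Q$ has degree less than $2a$.

Let $K_+$ be the factor of $K_0$ that belongs to the roots near $e$. Then $t$ defines an element of $K_+$, and $B=\mcO[t]\subset K_+$ is an order with $B/\varpi=\mbF_q[t]/\tilde P$. The image of $\varpi^{-a}Q$ in $K_+$ lies in $B$ and reduces to $\tilde Q$. Since $dT/T=2\pi\,dt/(1-\varpi t^2)$, we find for $y\in B$ that $\mu_Q(y)\in\mcO$ and
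\begin{equation}\label{residue}
\mu_Q(y)\equiv2\sum_{\tilde P(t_0)=0}\Res_{t=t_0}\frac{y\,\tilde Q}{\tilde P}\,dt\mod\varpi.
\end{equation}
The ring $B$ is semi-local, so $SL_2(B)$ is generated by unipotent matrices. By \eqref{star}, this group fixes $\delta_P$ if $P$ is generic.

It follows that \emph{$\tilde P$ has no simple irreducible factor}. Indeed, we can make $P$ generic without changing $\tilde P$. A simple factor would give a direct factor of $B$ which is the ring of integers of an unramified extension $F_i/F$. The character $\eta_i$ would be ramified, contradicting (K2).

\emph{Step 4: There is a pair in $\Sigma$ with $\tilde P$ and $\tilde Q$ coprime.} Choose a pair for which the greatest common divisor has minimal degree, and suppose that it has an irreducible factor $\vartheta$. After replacing $P$ by $P+Q$ if necessary, we have $\ord_\vartheta\tilde P\leq\ord_\vartheta\tilde Q$. We may also take $P$ generic.

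Let $1_\vartheta\in B$ be the idempotent attached to $\vartheta$. Vary $Q$ only in the factor $1_\vartheta K_0$. In this way $\delta_P$ defines a non-zero vector in the space $\mcK$ of that factor, fixed by $n^-(1_\vartheta)$. By (K1), it is not fixed by $n(\varpi^{-1}1_\vartheta)$. So there is a pair $(P,Q_1)\in\Sigma$ such that $Q_1$ agrees with $Q$ in the other factors and $\mu_{Q_1}(1_\vartheta)$ is a unit.

By \eqref{residue}, $\ord_\vartheta\tilde Q_1<\ord_\vartheta\tilde P$. Modulo the other primary factors of $\tilde P$, we have $\tilde Q_1\equiv\tilde Q$. The greatest common divisor has become smaller, which is a contradiction.

\emph{Step 5: Conclusion.} Take a pair as in Step 4, with $P$ generic. Let $\varrho$ be the radical of $\tilde P$. It has degree at most $a$ by Step 3. Every element of $B/\varpi$ that is congruent to $1$ modulo $\varrho$ lifts to a square in $B^\times$. Using the diagonal matrices in $SL_2(B)$, we can therefore replace $\tilde Q$ by any polynomial of degree less than $2a$ in its class modulo $\varrho$, without leaving $\Sigma$. Take the remainder modulo $\varrho$, and add $\varrho$ if the derivative of the remainder is zero. Now $\deg\tilde Q\leq a$ and $\tilde Q'\neq0$.

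As $\tilde P$ and $\tilde Q$ are coprime, the Wronskian $\tilde P'\tilde Q-\tilde P\tilde Q'$ is non-zero. Its degree is less than $3a$. On the other hand, the three polynomials $\tilde P$ and $\tilde P\pm\tilde Q$ are pairwise coprime of degree $2a$, and none has a simple factor. Each of them shares a factor of degree at least $a$ with its derivative, and these three factors divide the Wronskian. This is impossible.
\end{proof}

\subsection{Transfer of the test function}
\begin{proof}[Proof of Theorem \ref{thmFL}]
By \eqref{zeta}, we have to show that $\delta=\Lat-\zeta(\,\cdot\,;0)$ vanishes on $X_m$. Lemma \ref{formal} gives (A) and (B), and it gives (C) by induction on $m$. Lemma \ref{descent} gives (D). So Theorem \ref{vanishing} applies.
\end{proof}

\section{The Arithmetic Fundamental Lemma}

Let $F=\mbQ_p$. We define a function on $X_m$ by
$$\delta(P,Q)=\begin{cases}\Int(P,Q)\log p+2\,\zeta'(P,Q;0)&\text{if $(P,Q)$ is non-split,}\\0&\text{otherwise.}\end{cases}$$
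Our task is to verify condition (D) for $\delta$.

\subsection{Global cycles}
Choose an imaginary quadratic field $\bE\subset\mbC$ with $\bE_p=E$. Consider those $P\in\mcP$ for which $\chi$ is an irreducible polynomial over $\bE$ whose complex roots all have absolute value one. They are dense, by weak approximation at $p$, at $\infty$ and at a split prime. Fix such a $P$. Then $\bK=\bE[T]/\chi$ is a CM field. Its totally real subfield $\bK_0$ has degree $n$, and $\bK_0\otimes\mbQ_p=K_0$.

Let $\xi_0\in\bK_0$ be totally positive and such that $V=(\bK,\tr_{\bK/\bE}(\xi_0x\bar y))$ is non-split at $p$. If $n=2$, we also require that $V$ is anisotropic at some other prime. Such elements are dense among the non-split $\xi\in K_0^\times$. We identify $V_p=\mbV$ and put $(g_0,x_0)=(T,1)\in U(V)\times V$. Let $\mbA^p$ denote the finite adeles away from $p$. Let $W$ be the hermitian space of signature $(n-1,1)$ with $W(\mbA^p)=V(\mbA^p)$. It is split at $p$, and we fix a self-dual lattice $\Lambda\subset W_p$.

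For a neat compact open subgroup $\mcU\subset U(V)(\mbA^p)$, let $\mcM$ be the integral model of the unitary Shimura variety of $W$ of level $\Stab(\Lambda)\,\mcU$ from \cite[\S5]{RSZ3}. It classifies an elliptic curve with CM by $\mcO_{\bE}$, an abelian scheme whose $p$-divisible group satisfies the conditions defining $\mcN$, and a level structure. We rigidify the elliptic curve by a finite \'etale base change. Then $\mcM$ is a smooth scheme over $\mcO_{\bH,(p)}$, for a finite extension $\bH/\bE$ unramified above $p$. We use three of its properties.\smallskip\\
(i) For each $\bE$-embedding $\bH\to\mbC$, the complex fiber is $U(W)(\mbQ)\backslash\mathcal D\times U(W)(\mbA_f)/\Stab(\Lambda)\,\mcU$. Here $\mathcal D$ is the space of negative lines.\smallskip\\
(ii) For each $\bE$-embedding $\bH\to\breve E$, the completion of $\mcM_{\mcO_{\breve E}}$ along the supersingular locus is $U(V)(\mbQ)\backslash\mcN\times U(V)(\mbA^p)/\mcU$, see \cite[Theorem 6.30]{RZ}.\smallskip\\
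(iii) Each connected component of $\mcM_{\mcO_{\breve E}}$ has irreducible special fiber \cite[Corollary 4.1.11]{MP}.\smallskip

Let $f^p\in C_c^\infty(U(V)(\mbA^p))$ and $\phi^p\in C_c^\infty(V(\mbA^p))$ have rational values, and take $\mcU$ small enough to fix them. For rational $r>0$, let $\mcZ(r)$ be the Kudla--Rapoport divisor of homomorphisms of length $r$, weighted by $\phi^p$.

We recall the derived CM cycle of \cite[\S7]{Z21}. A fixed point of the Hecke correspondence of a double coset of $\mcU$ carries a unitary self-quasi-isogeny. Consider the open and closed part of the fixed scheme where its characteristic polynomial is $\chi$. This part is proper over $\mcO_{\bH,(p)}$, since abelian varieties with CM have potentially good reduction. Its generic fiber is finite and reduced.

The diagonal of $\mcM$ is a regular immersion of codimension $n-1$. So the derived structure sheaf of this fixed scheme is a rational combination of classes of proper curves and points \cite[Appendix B]{Z21}. Weighting the double cosets by $f^p$ gives a $1$-cycle $\mcC$ on $\mcM$.

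If an abelian variety with an action of $\bK$ receives a non-zero $\bE$-linear map from the elliptic curve, then it is isogenous to a power of that curve. By the signature condition this happens only on the supersingular locus. So $\mcC$ meets $\mcZ(r)$ only there.

For $\xi\in(\bK_0\otimes\mbA^p)^\times$, let $(g,x)$ be a pair over $\mbA^p$ with invariants $(\chi,\xi)$, and put
$$\beta(\xi)=\int_{U(V)(\mbA^p)}f^p(h^{-1}gh)\,\phi^p(h^{-1}x)\,dh,\qquad\Vol(\mcU)=1.$$
If there is no such pair, put $\beta(\xi)=0$. Let $\xi\in\bK_0^\times$ with $\beta(\xi)\neq0$. By the Hasse principle, $\xi$ corresponds to one rational orbit of pairs on $V$ if it is totally positive. It corresponds to one rational orbit on $W$ if it has exactly one negative conjugate $\xi_-$. Unfolding (ii) as in \cite[\S9]{Z21} gives, over $\mcO_{\breve E}$,
\begin{equation}\label{unfoldp}
(\mcZ(r)\cdot\mcC)=\sum_{\xi\gg0,\ \tr\xi=r}\Int_P(\xi)\,\beta(\xi).
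\end{equation}

\subsection{Comparison of germs}

\begin{prop}\label{inK}
The function $\delta_P$ lies in $\mcK$.
\end{prop}
\begin{proof}
We may work on one class of $K_0^\times$ modulo norms from $K$ at a time. Choose $\xi_0$ in a given non-split class, and let $f^p$ be the characteristic function of $\mcU g_0\mcU$. The group $\Gamma$ of elements of $\bK$ of norm one that lie in $\mcU$ is torsion-free, discrete and cocompact in $K^1$. By (ii), $\Gamma\backslash\mcN^{g_0}$ is open and closed in the completion of the fixed scheme along the supersingular locus.

On the special fiber of the fixed scheme, the $p$-divisible group is isogenous to a product of isoclinic factors, indexed by the $p$-adic places of $\bK$. Their heights and dimensions are locally constant. So a vertical curve that meets the supersingular locus is contained in it. Pulling back the decomposition of the derived structure sheaf to $\mcN^{g_0}$, we obtain
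$$\Int(g_0,x)=\sum_{t\in\Gamma}\Big(\sum_Cn_C\,G_C(tx)+\sum_{z\bmod\Gamma}G_z(tx)\Big).$$
The inner sums are finite. The first runs over projective curves in $\mcN_{\rm red}$, with $n_C\in\mbQ$, and the second over the fixed points in the generic fiber. By Section \ref{fixed}, there is a $\phi\in C_c^\infty(\mbV)$ with
$$\Int(g_0,x)=\sum_{t\in\Gamma}\phi(tx)+\sum_{\eta_i\neq1}\Big(\sum_\sigma\max\{\val\sigma(x_i),0\}\Big)\Big(\sum_{\Lambda'\subset\mbV^{(i)}}1_{\Lambda'}(x^i)\Big),$$
where $\Lambda'$ runs over the self-dual $g_0$-stable lattices.

The left hand side and the second sum are invariant under $K^1$. Averaging over $K^1/\Gamma$ shows that the first sum is a multiple of $O(\xi,\phi)$.

For small $x_i$, the sum over $\sigma$ is $-\log|\xi_i|_i/\log p$ plus a constant. The sum over $\Lambda'$ is the limit of $\Lat_P$ as the $i$-th variable tends to zero within the opposite norm class. Hence, on our class,
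$$\Int_P\cdot\log p\equiv-\sum_{\eta_i\neq1}D_i\Lat_P\mod\mcK.$$
By Theorem \ref{thmFL}, $\zeta_P(\,\cdot\,;0)=\Lat_P$, and this function vanishes on our class. So Lemma \ref{germ} says that $2\zeta_P'(\,\cdot\,;0)\equiv\sum D_i\Lat_P$ there. The two singular terms cancel.
\end{proof}

\subsection{Modularity}
We call $f^p$ \emph{balanced} if the generic fiber of $\mcC$ has degree zero on every geometric connected component of $\mcM$. In this subsection $\bpi$ is the real number $3.14\ldots$, $\tau$ lies in the upper half plane, $y=\operatorname{Im}\tau$ and $\be(\tau)=\exp(2\bpi i\tau)$.

Let $\Phi$ be a Schwartz function on $\mbA_{\bK_0}^2$. Its partial Fourier transform defines a Godement--Eisenstein series on $SL_2(\mbA_{\bK_0})$ for the character of $\bK/\bK_0$, holomorphic at $s=0$. For $\xi\neq0$, its $\xi$-th Fourier coefficient at $h$ is the adelic integral $O(\xi,h\Phi,s)$, where $h$ acts by the Weil representation; compare \cite[\S12]{Z21}.

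At each real place we take $\Phi_\infty(a,b)=\frac12(a+b)e^{-\bpi(a^2+b^2)}$, which has weight one. Put $E_1(x)=\int_1^\infty e^{-xt}\,dt/t$. The substitution $t=|\xi|^{-1/2}e^w$ gives
$$\begin{aligned}
O(\xi,\Phi_\infty,0)&=e^{-2\bpi\xi}&&\text{for }\xi>0,\\
O(\xi,\Phi_\infty,s)&=-\tfrac s2\,E_1(4\bpi|\xi|)\,e^{-2\bpi\xi}+O(s^2)&&\text{for }\xi<0.
\end{aligned}$$

Since $\chi$ is separable, $\beta$ is a finite sum of products of local integrals of the type $O(\cdot,\phi)$. The facts recalled in Section \ref{weil} hold at every finite place. So there is a $\Phi^p$ with $O(\cdot,\Phi^p,0)=\beta$. We choose the measure and $\Phi^p$ with rational values. Restricting to $SL_2$ over $\mbQ$, we get for each $\Phi_p$ a modular form $\mathrm{Eis}(\tau,s,\Phi_p)$ of weight $n$ and moderate growth.

\begin{prop}\label{modular}
Let $f^p$ be balanced. Then there is an integer $M$ prime to $p$ such that
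$$\sum_{\xi\gg0}\delta_P(\xi)\,\beta(\xi)\,\be(\tau\tr\xi)$$
is, up to an additive constant, a holomorphic modular form of weight $n$ for $\Gamma(M)$.
\end{prop}
\begin{proof}
\emph{Step 1: The derivative of the Eisenstein series.} Let $\Phi_s$ be as in Lemma \ref{descent}, and let $J(\tau)$ be the derivative of $\mathrm{Eis}(\tau,s,\Phi_s)$ at $s=0$. Put $\phi=1_\Lambda\otimes\phi^p$, and consider the Siegel theta function of weight $n-2$,
$$\Theta(\tau;z,h)=y\sum_{x\in W}\phi(h^{-1}x)\,e^{4\bpi y(x_z,x_z)}\,\be\big((x,x)\tau\big).$$
Here $x_z$ is the projection of $x$ to the negative line $z$. Both $J$ and $\Theta$ are modular for some $\Gamma(M)$ with $M\geq3$ prime to $p$.

Write $\sum'$ for a sum over the $\xi\in\bK_0^\times$ with exactly one negative conjugate. By Theorem \ref{thmFL} and the archimedean formulas,
$$J(\tau)=c_0+c_1\log y+\sum_{\xi\gg0}a(\xi)\,\be(\tau\tr\xi)-\frac12\sideset{}{'}\sum\Lat_P(\xi)\,\beta(\xi)\,E_1(4\bpi y|\xi_-|)\,\be(\tau\tr\xi).$$
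For $\xi\gg0$ we have $\Lat_P(\xi)\beta(\xi)=0$, so only derivatives at finite places contribute to $a(\xi)$. Thus
\begin{equation}\label{coefficient}
a(\xi)\in\zeta_P'(\xi;0)\,\beta(\xi)+\sum_{l\neq p}\mbQ\log l,
\end{equation}
and the first term lies in $\mbQ\log p$.

An element of $U(W)(\mbQ)$ with characteristic polynomial $\chi$ has exactly one fixed point $z\in\mathcal D$, and there $(x_z,x_z)=\xi_-$. We evaluate $\Theta$ on the complex fiber of $\mcC$ and unfold (i). The term $x=0$ drops out because $f^p$ is balanced, and we get
$$\Theta(\tau;\mcC)=y\sideset{}{'}\sum\Lat_P(\xi)\,\beta(\xi)\,e^{-4\bpi y|\xi_-|}\,\be(\tau\tr\xi).$$
So the lowering operator $-2iy^2\partial/\partial\bar\tau$ sends $J$ to $\frac12\Theta(\tau;\mcC)+c_1y$. As $y$ is not modular, $c_1=0$.

\emph{Step 2: Borcherds products.} Let $c(r)$, for $r\in M^{-1}\mbZ_{>0}$, be finitely many rational numbers such that $\sum c(r)a_r=0$ for every holomorphic form $\sum a_r\be(r\tau)$ of weight $n$ for $\Gamma(M)$. This space of forms has a basis with rational coefficients. It therefore suffices to show that our series satisfies all such relations.

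By Serre duality, there is a weakly holomorphic form $\mathfrak f$ of weight $2-n$ for $\Gamma(M)$ which equals $\sum c(r)\be(-r\tau)+o(1)$ at $\infty$ and vanishes at the other cusps; compare \cite{Bor2}. We apply \cite[Theorem 13.3]{Bor1} to the vector valued form induced from $\mathfrak f\cdot\phi$. It has no constant term, and the multiplier of its product has finite order \cite{Bor2}. After scaling the $c(r)$, we obtain a meromorphic function $\Psi$ on the complex fiber with
$$-\log|\Psi(z,h)|^2=\frac1M\int^{\rm reg}_{\Gamma(M)\backslash\mathbb H}\mathfrak f(\tau)\,\Theta(\tau;z,h)\,\frac{d\operatorname{Re}\tau\,dy}{y^2}$$
up to a locally constant function. The singularities of the integral are those of $\sum_xc((x,x))\phi(h^{-1}x)E_1(4\bpi|(x_z,x_z)|)$. So $\operatorname{div}\Psi=\sum c(r)\mcZ(r)$.

Now evaluate on $\mcC$. By Step 1 and Stokes' theorem, the right hand side is twice the limit, for $y\to\infty$, of the constant Fourier coefficient of $\mathfrak fJ$. The terms involving $E_1$ tend to zero. Indeed, the $r$-th coefficient of $\mathfrak f$ is $O(e^{C\sqrt r})$, and it is paired with elements $\xi$ for which $|\xi_-|\geq r$. Hence
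\begin{equation}\label{CMvalue}
-\log|\Psi(\mcC)|^2=2\sum_{\xi\gg0}c(\tr\xi)\,a(\xi).
\end{equation}

\emph{Step 3: The product formula.} The complex fiber is compact, or its Baily--Borel boundary has codimension at least two. So $\Psi$ is algebraic and all units are locally constant. It follows that $\sum c(r)\mcZ(r)$ is the divisor of a rational function $\Psi_0$ on $\mcM_{\bH}$. On each complex fiber, $\Psi_0/\Psi$ is locally constant. As $f^p$ is balanced, \eqref{CMvalue} holds for $\Psi_0(\mcC)\in\bH^\times\otimes\mbQ$ under every $\bE$-embedding into $\mbC$.

Over $\mcO_{\breve E}$, the divisor of $\Psi_0$ differs from $\sum c(r)\mcZ(r)$ by a vertical divisor. By (iii) and because $f^p$ is balanced, this vertical divisor has intersection number zero with $\mcC$. So \eqref{unfoldp} gives, for every $\bE$-embedding into $\breve E$,
$$\val\Psi_0(\mcC)=\sum_{\xi\gg0}c(\tr\xi)\Int_P(\xi)\,\beta(\xi).$$
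There are $[\bH:\bE]$ embeddings of each kind. We compute the coefficient of $\log p$ in $\log|\Nm_{\bH/\mbQ}\Psi_0(\mcC)|$ in both ways. The logarithms of primes are linearly independent over $\mbQ$, so \eqref{coefficient} and \eqref{CMvalue} yield
$$\sum_{\xi\gg0}c(\tr\xi)\big(\Int_P(\xi)\log p+2\zeta'_P(\xi;0)\big)\beta(\xi)=0.$$
This is the required relation.
\end{proof}

\begin{prop}\label{invariance}
The function $\delta_P$ is fixed by $SL_2(\mbZ_p)$.
\end{prop}
\begin{proof}
By Proposition \ref{inK}, we can write $\delta_P=O(\cdot,\Phi_p,0)$. Let $f^p$ be balanced. Then $\mathrm{Eis}(\tau,0,\Phi_p)$ differs from the modular form of Proposition \ref{modular} by a constant. This constant is modular of weight $n$, hence zero. By strong approximation, the corresponding automorphic form on $SL_2(\mbA)$ is right invariant under $SL_2(\mbZ_p)$.

Let $k\in SL_2(\mbZ_p)$ and $\delta'=k\delta_P-\delta_P$. We obtain, for all $r$ and all balanced data,
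\begin{equation}\label{relation}
\sum_{\xi\gg0,\ \tr\xi=r}\delta'(\xi)\,\beta(\xi)=0.
\end{equation}
The function $\delta'$ is locally constant and supported on the non-split classes. So it is enough to show that $\delta'(\xi_0)=0$.

Fix a prime $l\neq p$. Away from $p$ and $l$, choose test functions whose orbital integral $\beta^l$ is non-zero at $\xi_0$. Fix a compact open neighborhood $C_0$ of $\xi_0$ in $(\bK_0\otimes\mbQ_l)^\times$. Let $\Xi$ consist of $\xi_0$ and of all totally positive $\xi\in\bK_0\cap C_0$ with $\tr\xi=\tr\xi_0$ and $\delta'(\xi)\beta^l(\xi)\neq0$. This set is bounded at all places, hence finite.

Since $g_0$ is not scalar, the invariant $\xi$ of $(hg_0h^{-1},x_0)$ is a non-constant polynomial function of $h\in SU(V)$. So we can choose $h$ in a compact subgroup of $SU(V)(\mbQ_l)$ for which this invariant lies in $C_0\setminus\Xi$. For small compact open neighborhoods $C_1$ of $g_0$ and $C_2$ of $x_0$, put
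$$f_l=1_{C_1}-1_{hC_1h^{-1}},\qquad\phi_l=1_{C_2}.$$
Take $\mcU$ to be normalized by $h$. Then $\mcC$ is the difference of a cycle and its translate by $h$. By strong approximation for $SU(W)$, the element $h$ preserves all geometric connected components. So $f^p$ is balanced. If $C_1$ and $C_2$ are small enough, then $\beta(\xi_0)\neq0$, and no other $\xi$ contributes to \eqref{relation} for $r=\tr\xi_0$. Hence $\delta'(\xi_0)=0$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thmAFL}]
Both sides vanish unless $(g,x)$ is integral. For non-split pairs we have $\zeta(P,Q;0)=0$ by Theorem \ref{thmFL}. So $\omega\,\dOrb=\zeta'(P,Q;0)$ by \eqref{zeta}, and the theorem says that $\delta=0$. Lemma \ref{formal} gives (A) and (B), and it gives (C) by induction on $m$. Propositions \ref{inK} and \ref{invariance} give (D). Theorem \ref{vanishing} finishes the proof.
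\end{proof}

We end with the resulting formula for the intersection numbers. It follows from \eqref{zeta} and the isomorphism $Q^{-1}R_0/R_0\cong\mcA_0/(P,Q)$.

\begin{cor}\label{closed}
Let $(g,x)\in U(\mbV)\times\mbV$ be integral, and let $I\subset\mcA_0$ be the annihilator of $R^\vee/R$. Then
$$\Int(g,x)=-2\sum_{N\subset\mcA_0/I}\epsilon(N)\len(N),$$
where $N$ runs over the ideals of the finite ring $\mcA_0/I$. In particular, $\Int(g,x)$ depends only on $I$ and not on $n$.
\end{cor}

\begin{rmk}
Let $n=2$, $P=Y-y$ and $Q=A$, and suppose that this pair is non-split. Then $\mcA_0/I=\mcO/\varpi^{l+1}$ with $l=\ord_p(y^2-4)$. Only the ideals $0$ and $\mcA_0/I$ have $\epsilon\neq0$, so $\Int=2(l+1)$. Here $\mcZ(x)$ consists of two canonical lifts, and $l+1$ is the deformation length given by Gross's formula, cf.\ \cite[Theorem 2.4]{Mih}.
\end{rmk}

\end{document}
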